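\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{defi}{Definition}[section]
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{proposition}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem{corollary}[defi]{Corollary}
\newtheorem{remark}[defi]{Remark}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diver}{\operatorname{div}}

\begin{document}

\title[Global existence for a Cahn--Hilliard--Canham--Helfrich flow]{Global existence through singularities for the Cahn--Hilliard--Canham--Helfrich system and the Willmore flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

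\begin{abstract}
Two-phase vesicles can bud and divide, so a flow that models them has to be continued past singularities. For coercive bending energies we prove that the Cahn--Hilliard--Canham--Helfrich system has a global generalized solution for every smooth closed oriented initial surface in $\R^3$, with no restriction on energy, genus or symmetry. The solution conserves mass, dissipates energy and may change its topology. Until a branch point forms, it is smooth apart from a locally finite set of times, and below an explicit energy threshold no branch point ever forms. The result includes the Helfrich and Willmore flows. In particular, every Willmore flow with energy below $12\pi$ extends to a global solution with finitely many singular times.
\end{abstract}

\maketitle

\section{Introduction}

Curvature driven surfaces that carry a diffusing species are a basic model for biomembranes, see \cite{ES10,ES10b,BGN17}. They are motivated by experiments such as \cite{BHW03}, in which vesicles with two lipid phases form buds and finally divide. A smooth family of closed surfaces cannot divide, so a theory of these models must go beyond classical solutions. In this paper we develop such a theory for the system of Garcke and Wilke \cite{GW}, who derived it and proved its local well-posedness.

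For a closed oriented surface $\Gamma$ immersed in $\R^3$ and a concentration $c$ on $\Gamma$, the energy is
\begin{equation}\label{energy}
\cE=\int_\Gamma\Big(\frac12\alpha(c)(H-\bar H(c))^2+\alpha^G(c)G+\frac\gamma2|\nabla_\Gamma c|^2+\Psi(c)\Big).
\end{equation}
We write $\nu$ for the unit normal, $L=-\nabla_\Gamma\nu$, $H=\operatorname{tr}L$ and $G=\frac12(H^2-|L|^2)$. With the normal velocity $V$ and the normal time derivative $\partial^\bullet$, the system reads
\begin{align}
\partial^\bullet c&=\diver_\Gamma(m(c)\nabla_\Gamma\mu)+cVH,\label{CH}\\
\mu&=-\gamma\Delta_\Gamma c+\Psi'+\tfrac12\alpha'(H-\bar H)^2-\alpha(H-\bar H)\bar H'+(\alpha^G)'G,\label{mu}\\
V&=-\cW-\mu cH,\label{V}
\end{align}
where all coefficients are evaluated at $c$ and
\begin{multline*}
\cW=\Delta_\Gamma\big(\alpha(H-\bar H)\big)+|L|^2\alpha(H-\bar H)-\tfrac12\alpha(H-\bar H)^2H\\
+\diver_\Gamma\big((H\operatorname{Id}-L)\nabla_\Gamma\alpha^G\big)+\gamma\nabla_\Gamma c\cdot L\nabla_\Gamma c-\big(\tfrac\gamma2|\nabla_\Gamma c|^2+\Psi\big)H .
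\end{multline*}
(In \cite{GW} the matrix $L$ in the second line is printed with the opposite sign. The signs above give the first variation of \eqref{energy} for $L=-\nabla_\Gamma\nu$.) Classical solutions conserve $\int_\Gamma c$ and satisfy
\begin{equation}\label{decay}
\frac{d}{dt}\cE=\int_\Gamma(\mu\,\partial^\bullet c+\cW V)=-\cD,\qquad \cD:=\int_\Gamma\big(V^2+m(c)|\nabla_\Gamma\mu|^2\big).
\end{equation}
The following hypotheses are in force throughout.
\begin{itemize}
\item[(R)] The functions $m,\alpha,\alpha^G,\bar H,\Psi$ are smooth. The first four are bounded together with each of their derivatives. The potential $\Psi$ and its derivatives grow at most polynomially.
\item[(P)] We have $\gamma>0$, $\inf m>0$, $\sup\alpha^G<\inf(\alpha^G+2\alpha)$, and $\Psi(s)/s^2\to\infty$ as $|s|\to\infty$.
\end{itemize}
The condition on $\alpha^G$ says that the quadratic part of the bending energy is uniformly positive definite after a constant multiple of $G$ has been added. For constant $\alpha^G$ it just means $\inf\alpha>0$. The quartic double-well potential is allowed.

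Our main result, Theorem \ref{thm:main}, states that \emph{every} smooth initial surface and concentration generate a solution on $[0,\infty)$ with the following properties.
\begin{itemize}
\item At each time it is a closed, possibly disconnected and possibly branched surface. For almost every time, \eqref{mu} and \eqref{V} hold in the strong sense away from finitely many points, and the balance of forces holds weakly across these points. Mass is conserved and \eqref{decay} holds as an integrated inequality.
\item Until a branch point forms, the solution is classical except at a locally finite set of times. At each of these it loses a fixed amount of energy, and its topology may change.
\item A branch point requires $\frac14\int_\Gamma H^2\ge12\pi$. This is excluded by an explicit bound on the initial energy.
\end{itemize}

For constant coefficients and $c\equiv0$, the system is the Helfrich flow, and it contains the Willmore flow. To our knowledge, global solutions for arbitrary initial surfaces were not known even in these cases. Kuwert and Sch\"atzle showed that the Willmore flow exists until curvature concentrates \cite{KS02}, and that it is global for spheres with energy at most $8\pi$ \cite{KS04}. Further global results need an energy bound together with restrictions on topology or symmetry, see \cite{DMSS,PR22,Sc24,BS26}. Above $8\pi$, singularities in finite or infinite time do occur \cite{Bl09}, as predicted numerically in \cite{MS02}. The closest result on continuation is \cite{DMRS}, where the Willmore flow is restarted from one particular singular surface, the inverted catenoid. A flow with surgery for spheres below $12\pi$ is discussed as a prospect in \cite{MBS}, and \cite[Open Question II.17]{LMR} asks for a flow starting from a branched surface. The minimizing movements of \cite{BKS} are global, but belong to a Wasserstein metric and hence to a different flow.

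Our restarting scheme is modelled on Struwe's treatment of the harmonic map flow \cite{St85}. Two obstacles are specific to the present problem. First, the terms $cVH$ and $\mu cH$, which come from mass conservation, have critical scaling and carry the factor $c$, which the energy does not bound. The system is therefore logarithmically supercritical, and the method of \cite{KS02} does not close. We overcome this with an inequality of Brezis--Gallouet type \cite{BG80}, used at a scale that depends on the solution. Second, the surface at a singular time may be branched, and then no local theory applies. In that case we pass to the limit in a sixth order regularization, using only elliptic estimates at fixed times.

The paper proceeds as follows. Section \ref{sec:reg} derives the regularized system, and Section \ref{sec:GS} introduces branched membranes. Section \ref{sec:FA} contains the interpolation inequalities and the notion of solution. We prove the a priori estimates in Section \ref{sec:est} and global existence in Section \ref{sec:global}.

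\section{Derivation of the regularized equations}\label{sec:reg}

A \emph{smooth membrane} $M=(\Sigma,f,c)$ consists of a closed oriented surface $\Sigma$, possibly disconnected or empty, a smooth immersion $f:\Sigma\to\R^3$ and a smooth function $c$ on $\Sigma$. Integrals, areas $|\cdot|$ and norms $\|\cdot\|_p$ refer to the induced measure $dA$. An integral over a ball $B_r(x)\subset\R^3$ is taken over its preimage. A \emph{classical solution} is a smooth family of smooth membranes with $\partial_tf=V\nu$ that solves the system.

We abbreviate $D=(D_1,D_2,D_3)=\nabla_\Gamma$ and $\Delta=\Delta_\Gamma$, let both act componentwise, and set
$$u:=(\nu,c):\Sigma\to\R^4,\qquad\text{so that}\quad |Du|^2=|L|^2+|Dc|^2 .$$
We use the standard identities
\begin{gather}
\int D_i\varphi=-\int\varphi H\nu_i,\quad [D_i,D_j]=(\nu_jL_{il}-\nu_iL_{jl})D_l,\quad \Delta\nu=-DH-|L|^2\nu,\label{id1}\\
\partial^\bullet dA=-HV\,dA,\quad \partial^\bullet\nu=-DV,\quad \partial^\bullet D\varphi=D\partial^\bullet\varphi+VLD\varphi+(DV\cdot D\varphi)\nu .\label{id2}
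\end{gather}
A \emph{monomial of order $j$ with $n$ factors} is a smooth coefficient $a(u)$ times a product of components of $D^{i_1}u,\dots,D^{i_n}u$, where $i_l\ge1$ and $\sum i_l=j$. We use two symbols for finite sums of monomials.
\begin{itemize}
\item In $P_j$, each monomial has order $j$ and at least two factors. Its coefficient is bounded together with each derivative.
\item In $Q_j$, each monomial has order at most $j$. Its coefficient and the derivatives of the coefficient grow at most polynomially in $c$.
\end{itemize}

Higher order curvature terms are known to prevent singularities, see \cite{Ma02}. We use
$$\cR:=\int\Big(\frac12|D^2u|^2+\frac14|Du|^4\Big).$$
Along any smooth evolution, \eqref{id1} and \eqref{id2} give
\begin{equation}\label{dy}
\frac{d}{dt}\,\frac12\int|D^2u|^2=\int(\Delta^2u+P_4)\cdot\partial^\bullet u+VP_5 .
\end{equation}
The term $|Du|^4$ only contributes further terms $P_4\cdot\partial^\bullet u$ and $VP_5$. Since $\partial^\bullet\nu=-DV$, and since $\cR$ contains $c$ only through its derivatives, we obtain
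$$\frac{d}{dt}\cR=\int\partial^\bullet c\,\diver_\Gamma J+V\cW_\cR,\qquad J=D\Delta c+P_3,\quad \cW_\cR=-\Delta^2H+P_5,$$
with a tangential field $J$. For $0\le\eps\le1$, the \emph{$\eps$-system} is \eqref{CH}--\eqref{V} with $\eps\diver_\Gamma J$ added to the right side of \eqref{mu} and $\eps\cW_\cR$ added to $\cW$. It has the form
\begin{align}
\mu&=-\gamma\Delta c+P_2+Q_1+\eps\diver_\Gamma J,\label{mueps}\\
-V-cH\mu&=\alpha\Delta H+P_3+Q_2+\eps(-\Delta^2H+P_5),\label{Veps}\\
\partial^\bullet u&=-d_2\Delta^2u+P_4+Q_3+\eps(d_3\Delta^3u+P_6)+\cB,\label{ueps}
\end{align}
where
$$d_2=\operatorname{diag}(\alpha,\alpha,\alpha,\gamma m),\quad d_3=\operatorname{diag}(1,1,1,m),\quad \cB=\big(D(cH\mu),\,cHV\big).$$
Given $\eps$, formulas \eqref{mueps} and \eqref{Veps} define $\mu$, $V$ and hence $\cD$ on every smooth membrane.

Write the surface as a normal graph over the initial immersion. Then the equation for the height function does not contain the highest derivatives of $c$. The principal symbol is thus triangular, with diagonal entries $\gamma m|\xi|^4,\alpha|\xi|^4$ if $\eps=0$ and $\eps m|\xi|^6,\eps|\xi|^6$ if $\eps>0$. As in \cite{GW}, the theory of quasi-linear parabolic systems \cite{PS16} and parabolic regularity provide a unique maximal classical solution for every smooth initial membrane.

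Adding a constant to $\alpha^G$ does not change the equations. By (P) we may therefore assume from now on that $\sup\alpha^G<0<\inf(\alpha^G+2\alpha)$. If $L^\circ$ is the trace-free part of $L$, then
\begin{equation}\label{convex}
\tfrac12\alpha H^2+\alpha^GG=\tfrac14(2\alpha+\alpha^G)H^2-\tfrac12\alpha^G|L^\circ|^2 .
\end{equation}
Hence there are $K\ge0$ and $\lambda>0$ such that the integrand $e$ of $\cF:=\cE+K|\Sigma|$ satisfies
\begin{equation}\label{coercive}
e\ge\lambda\big(|Du|^2+|\Psi(c)|+c^2+1\big).
\end{equation}
We also need $\cE_*:=\cE-(\sup\alpha^G)\int G$. Along a classical solution it differs from $\cE$ by a constant.

Solutions of the $\eps$-system conserve $\int c$ and satisfy
\begin{equation}\label{decayeps}
\frac{d}{dt}(\cE+\eps\cR)=-\cD,\qquad \frac{d}{dt}(\cF+\eps\cR)=-\cD-K\int HV\le-\frac12\cD+C_0\cF .
\end{equation}
On a bounded time interval we therefore have
\begin{equation}\label{Lambda}
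\sup_t\,(\cF+\eps\cR)+\int\cD\,dt\le\Lambda,
\end{equation}
where $\Lambda$ depends only on the initial value of $\cF+\eps\cR$ and on the length of the interval. All constants below may depend on the constitutive functions.

\section{Geometric setting}\label{sec:GS}

We recall some consequences of Simon's monotonicity formula \cite[\S1]{Si93}. A connected closed immersed surface satisfies
\begin{equation}\label{simon}
\int H^2\ge16\pi,\quad (\operatorname{diam}f(\Sigma))^2\le C|\Sigma|\int H^2,\quad |f^{-1}(B_r(x))|\le Cr^2\int H^2 .
\end{equation}
If $N$ is a compact immersed surface, $x\in f(N)$ and $f(\partial N)\cap B_r(x)=\emptyset$, then
\begin{equation}\label{lower}
1\le C\int_{N\cap f^{-1}(B_r(x))}(r^{-2}+H^2).
\end{equation}

\begin{defi}
A \emph{branched membrane} $M=(\Sigma,f,c)$ consists of a closed Riemann surface $\Sigma$, possibly disconnected or empty, a function $c\in W^1_2(\Sigma)$ and a map $f\in W^2_2(\Sigma;\R^3)$ with $\int|L|^2<\infty$. In a complex coordinate centred at any $p\in\Sigma$, the induced metric is required to be $|z|^{2b(p)}e^{2w}|dz|^2$ with $b(p)\in\mathbb N_0$ and $w\in C^0\cap W^1_2$. The finitely many points with $b(p)\ge1$ are the \emph{branch points}. If there are none, $M$ is \emph{unbranched}.
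\end{defi}

These maps are the branched conformal immersions of \cite[\S3]{KL12}. They satisfy the area bound in \eqref{simon} and the Li--Yau inequality
\begin{equation}\label{LY}
4\pi\sum_{p\in f^{-1}(x)}(b(p)+1)\le\frac14\int H^2 .
\end{equation}
To compare membranes of different topology, we use the measure
$$\omega(M):=(f,u)_\#\,dA\quad\text{on }\R^3\times\R^4 .$$
Convergence of such measures is tested with bounded continuous functions.

A sequence of smooth membranes $M_k$ is \emph{bounded} if $\sup_k\cF(M_k)<\infty$ and if, for each $a>0$, all components of area at least $a$ lie in a ball independent of $k$. For a bounded sequence and a branched membrane $M$ we write $M_k\to M$ if $|\Sigma_k|\to|\Sigma|$ and the following holds. There are a finite set $Z\subset\Sigma$, open sets $\Omega_k$ exhausting $\Sigma\setminus Z$, and orientation preserving embeddings $\phi_k:\Omega_k\to\Sigma_k$ such that, on each compact subset of $\Sigma\setminus Z$,
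$$f_k\circ\phi_k\rightharpoonup f\ \text{ in }W^2_2,\qquad c_k\circ\phi_k\rightharpoonup c\ \text{ in }W^1_2,$$
and the metrics induced by $f_k\circ\phi_k$ are uniformly equivalent to a fixed smooth metric. We suppress $\phi_k$ from now on. The set $Z$ may always be enlarged.

\begin{proposition}\label{pro:compact}
Every bounded sequence has a convergent subsequence. If $M_k\to M$, then the following holds.
\begin{itemize}
\item[(a)] If functions $g_k$ on $\Sigma_k$ are equi-integrable and $g_k\rightharpoonup g$ in $L_{1,\rm loc}(\Sigma\setminus Z)$, then $\int g_k\to\int g$. In particular, $\omega(M_k)\to\omega(M)$ and $\int c_k\to\int c$.
\item[(b)] The functionals $\cE$, $\cE_*$ and $\int\varphi(f)e$, with $0\le\varphi\in C_c(\R^3)$, are lower semicontinuous along the sequence.
\item[(c)] If $\int_{B_\rho(x_k)}|Du_k|^2\ge\delta$ for some points $x_k$ and all large $k$, then
$$\cF(M)-\sup_x\int_{B_{3\rho}(x)}e\le\limsup_k\cF(M_k)-\lambda\delta .$$
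\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{coercive}, \eqref{simon} and the Gauss--Bonnet theorem, the number and the genera of the components are bounded. We apply the bubble tree theorem of Chen and Li to each component. It states that immersions of a fixed closed surface into a fixed ball, with bounded area and bounded $\int H^2$, have a subsequence which either shrinks to a point or has all the properties required of $f_k$ above, including convergence of the area. See \cite[Theorem 1]{CL14} and the description of the convergence that follows it; the bounds for the metrics are those of H\'elein's theorem \cite[Theorem 5.1]{KL12}, on which the construction rests. Components whose area tends to zero do not contribute to the limit.

By \eqref{coercive}, a subsequence of $c_k$ converges weakly in $W^1_{2,\rm loc}(\Sigma\setminus Z)$. The limit has finite Dirichlet integral. This integral is conformally invariant and punctures are removable, so $c\in W^1_2(\Sigma)$.

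On compact subsets of $\Sigma\setminus Z$, the differentials $df_k$ converge boundedly in measure, and $u_k\rightharpoonup u$ in $W^1_2$. The part of $\Sigma_k$ outside a large compact subset has small area, because the total areas converge. This proves (a). By \eqref{convex}, the integrands in (b) are convex in $Du$ and bounded below. So (b) follows from the standard lower semicontinuity theorem and the convergence of the areas.

For (c) we may assume that $x_k\to x$ or $|x_k|\to\infty$. In the first case apply (b) with $0\le\varphi\le1$, $\varphi=0$ on $B_{2\rho}(x)$ and $\varphi=1$ on $f(\Sigma)\setminus B_{3\rho}(x)$. In the second case take $\varphi=1$ on $f(\Sigma)$.
\end{proof}

The limit depends on the subsequence. The next lemma shows that $\omega$ determines everything we need, even where sheets overlap.

\begin{lemma}\label{lem:local}
Let $M,M'$ be branched membranes. There is a Borel function $h_1$ such that $Du=h_1(f,u)$ almost everywhere on both. If on both membranes $Du$ and $D^2u$ are of class $W^1_{2,\rm loc}$ outside a finite set, the same is true of $D^2u$ and $D^3u$. Thus, if $\omega(M)=\omega(M')$, integrals of functions of $f,u$ and these derivatives agree on $M$ and $M'$.
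\end{lemma}

\begin{proof}
Up to a null set, $\Sigma\sqcup\Sigma'$ is a countable union of compact sets $A_i$ on which $f$ is bi-Lipschitz and $u$ is Lipschitz. The function $u_i=u\circ(f|_{A_i})^{-1}$ on the rectifiable set $f(A_i)$ has approximate tangential gradient $Du\circ(f|_{A_i})^{-1}$. At $\mathcal H^2$-almost every point of $\{u_i=u_j\}\subset f(A_i)\cap f(A_j)$, the two tangent planes and the two gradients coincide. We let $h_1(x,y)$ be the gradient of $u_i$ at $x$, where $i$ is the least index with $u_i(x)=y$. For higher derivatives, repeat the argument with $Du$ and $D^2u$ in place of $u$.
\end{proof}

Inequality \eqref{LY} excludes branch points only below $8\pi$. For limits of immersions we can do better by a parity argument. It uses the $\mathbb Z_2$-valued twisting of a curve on an immersed surface, cf.\ \cite{Pi85}.

\begin{lemma}\label{lem:parity}
If $M_k\to M$ and $M$ has a branch point, then $\frac14\int H^2\ge12\pi$ on $M$.
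\end{lemma}

\begin{proof}
Let $x$ be the image of a branch point and $f^{-1}(x)=\{p_1,\dots,p_n\}\subset Z$. We show that $\sum b(p_i)$ is even. Then $\sum(b(p_i)+1)\ge3$, and \eqref{LY} applies.

Choose $r>0$ with $f(Z)\cap B_{4r}(x)=\{x\}$. Remove from $\Sigma$ coordinate discs of a small radius $s$ around the points of $Z$, of total area less than $a$. Let $N_k$ be the closure of the complement in $\Sigma_k$ of what remains. For large $k$ we have $|N_k|<a$, and $f_k(\partial N_k)$ misses the shell $B_{3r}(x)\setminus B_r(x)$. Suppose that a component of $N_k$ crosses the shell. Then \eqref{lower}, applied to $l$ disjoint balls of radius $r/l$, gives $l\le C(l^2a/r^2+\sup_k\cF(M_k))$. This is false if we first fix $l$ large and then $a$ small. Hence the $n$ circles around the $p_i$ bound a compact oriented surface $N\subset\Sigma_k$ without closed components.

Let $\cV\simeq SO(3)$ be the space of linearly independent pairs in $\R^3$, so that $H_1(\cV)=\mathbb Z_2$. In polar coordinates $z=\varrho e^{i\theta}$, each circle carries a loop $(\varrho\,\partial_\varrho f_k,\partial_\theta f_k)$ in $\cV$. A trivialization of $TN$ defines, through $df_k$, a map $N\to\cV$, and the classes of its boundary loops add up to zero. The winding numbers of $(\partial_\varrho,\partial_\theta)$ relative to the trivialization add up to $\chi(N)\equiv n$ modulo $2$. So the classes of our $n$ loops add up to $n$.

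For almost every $s$, Fubini's theorem and Fatou's lemma give a subsequence along which these loops converge uniformly in $\cV$ to those of $f$. Near $p_i$, put $b=b(p_i)$ and $\Theta=z^{-b}\partial_zf$. Then $\Theta\cdot\Theta=0$, and $|\Theta|=e^w/\sqrt2$ is bounded above and below. The tangential part of $\partial_z^2f$ is $(b/z+2\partial_zw)\partial_zf$, and $\partial_z\partial_{\bar z}f$ is normal. Hence
$$|\nabla\Theta|\le C(|\nabla w|+|L||\partial_zf|)\in L_2 .$$
We can therefore choose $s$ so that $\Theta$ has small oscillation on each circle. Since $\varrho\,\partial_\varrho f-i\partial_\theta f=2z^{b+1}\Theta$, the loop of $f$ is then homotopic to $b+1$ full rotations of a fixed pair. Its class is $b+1$. We conclude that $\sum(b(p_i)+1)\equiv n$ modulo $2$.
\end{proof}

\begin{lemma}\label{lem:time}
Consider a classical solution of the $\eps$-system satisfying \eqref{Lambda}. The area of each component, and $\int\varphi\,d\omega$ for $\varphi\in C_c^\infty(\R^7)$, are $\frac12$-H\"older continuous in time, with constants depending only on $\Lambda$ and $\varphi$. So is the barycentre of a component while its area is at least $a>0$, with a constant depending on $\Lambda$ and $a$.
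\end{lemma}

\begin{proof}
By \eqref{CH} and \eqref{id2},
$$\frac{d}{dt}\int\varphi(f,u)=\int V\nu\cdot\nabla_x\varphi-\varphi HV-\nabla_\nu\varphi\cdot DV+\partial_c\varphi\,\big(\diver_\Gamma(mD\mu)+cHV\big).$$
After integration by parts this is bounded by $C\int(|V|+|D\mu|)(1+|Du|)\le C\cD^{1/2}$. On a component with area $A$ and barycentre $\bar x$ we have $A'=-\int HV$ and $A\bar x'=\int V\nu-(f-\bar x)HV$. Both are bounded by $C\cD^{1/2}$, in view of \eqref{simon}.
\end{proof}

\section{Functional analytic setting}\label{sec:FA}

\subsection{Interpolation inequalities}

On a smooth membrane, the Michael--Simon inequality \cite{MS73} reads $\|v\|_2\le C\int(|Dv|+|H||v|)$. Hence there is a universal $\delta_0\in(0,1)$ such that
\begin{equation}\label{sob}
\|v\|_2\le C\|Dv\|_1,\qquad \|v\|_p\le C(p,|\Sigma|)\|Dv\|_2\quad(p<\infty)
\end{equation}
for Lipschitz functions $v$ with $\int_{\{v\ne0\}}|Du|^2\le\delta_0$. The second inequality follows by applying the first to a power of $|v|$. The next lemma is a variant of the inequalities in \cite{KS02}.

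\begin{lemma}\label{lem:int}
Let $0\le\eta\le1$ be Lipschitz with $\int_{\{\eta>0\}}|Du|^2\le\delta\le\delta_0$. Let $k\ge2$ and $Y=1+\int\eta^{2k-2}|D^ku|^2$. Let $\Pi$ be a product of $n\ge2$ factors $|D^iu|$, $1\le i\le k$, of total order $j\le2k$. Then, with integrals over $\{\eta>0\}$,
\begin{itemize}
\item[(a)] $\|\eta^{i-2/p}D^iu\|_p\le CY^{(i-2/p)/(2k-2)}$ for $1\le i<k$ and $2\le p<\infty$;
\item[(b)] $\int\eta^{j-2}\Pi\le CY^{(j-2)/(2k-2)}$;
\item[(c)] $\int\eta^{2k-2}\Pi\le C_k\delta^{1/2}Y+C$ if $j=2k$ and $n\ge3$.
\end{itemize}
Here $C$ depends on $k,p$ and $\|D\eta\|_\infty$, and $C_k$ depends only on $k$.
\end{lemma}

\begin{proof}
After multiplying $\eta$ by a constant we may assume $|D\eta|\le1$. This does not affect $C_k$, since the left side of (c) scales like $Y-1$. Let $[\,\cdot\,]_p$ be the $L_p$-norm for the measure $\eta^{-2}dA$. Put $v_i=\eta^i|D^iu|$ and $S_i=[v_1]_2+\dots+[v_i]_2$, so that $S_1\le\delta^{1/2}$.

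One integration by parts gives $[v_i]_2^2\le C[v_{i-1}]_2([v_i]_2+[v_{i+1}]_2)$ for $i\ge2$. Hence $S_i^2\le CS_{i-1}S_{i+1}$, and consequently
$$S_i\le CS_1^{\frac{k-i}{k-1}}S_k^{\frac{i-1}{k-1}},\qquad S_k\le C(S_1+[v_k]_2).$$
For integers $s\ge2$, \eqref{sob} applied to $v_i^s/\eta$ yields $[v_i]_{2s}^s\le C[v_i]_{2s-2}^{s-1}S_{i+1}$. By induction and H\"older's inequality,
$$[v_i]_p\le CS_i^{2/p}S_{i+1}^{1-2/p}\le CS_1^{1-\vartheta}S_k^{\vartheta},\qquad \vartheta=\frac{i-2/p}{k-1}.$$
This proves (a), and the final bound also holds for $i=k$, $p=2$. We now apply H\"older's inequality to $\Pi$ with exponents in $[2,\infty)$, giving the exponent $2$ to factors of order $k$. If $n\ge3$, there is at most one such factor. The result is
$$\int\eta^{j-2}\Pi\le C_kS_1^{n-\vartheta}S_k^\vartheta,\qquad\vartheta=\frac{j-2}{k-1}\le2,$$
which gives (b) and (c).
\end{proof}

We call a monomial \emph{critical} if it has a bounded coefficient and is of the type in (c). For a Lipschitz weight $\chi\ge0$, Bochner's formula gives
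$$\int\chi|D^2\varphi|^2=\int\chi(\Delta\varphi)^2+O\Big(\int\chi|L|^2|D\varphi|^2+|D\chi||D\varphi||D^2\varphi|\Big).$$
Together with \eqref{id1}, this shows
\begin{equation}\label{bochner}
\begin{aligned}
\int\chi|D^3u|^2&\sim\int\chi\big((\Delta H)^2+|D\Delta c|^2\big),\\
\int\chi|D^4u|^2&\sim\int\chi|\Delta^2u|^2\sim\int\chi\big(|D\Delta H|^2+(\Delta^2c)^2\big).
\end{aligned}
\end{equation}
Here $\sim$ means equality up to critical terms of order $2k$ with weight $\chi$ and products $\Pi$ of order $2k-1$ with weight $|D\chi|$, where $k=3$ in the first line and $k=4$ in the second.

The global versions of these inequalities hold under the condition
\begin{equation}\label{small}
\int_{B_\rho(x)}|Du|^2\le\delta\quad\text{for all }x\in\R^3 .
\end{equation}
We set $Y_k:=1+\|D^ku\|_2^2$.

\begin{lemma}\label{lem:glob}
Assume $\cF\le\Lambda$ and \eqref{small} with $\delta\le\delta_0$. Then (a)--(c) of Lemma \ref{lem:int} hold with $\eta=1$ and $Y=Y_k$, and
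\begin{equation}\label{sobglob}
\|v\|_2\le C(\|Dv\|_1+\|v\|_1).
\end{equation}
Moreover, there is $a_0>0$ such that, for $0<a\le a_0$ and $n\in\mathbb N$,
\begin{equation}\label{BG}
\|v\|_\infty^2\le C\big(a^{-1}\|v\|_2^2+n\|Dv\|_2^2+(2^{-n}a)^{1/2}\|Dv\|_4^2\big).
\end{equation}
The constants $C$ and $a_0$ depend on $\Lambda$ and $\rho$, while $C_k$ still depends only on $k$.
\end{lemma}

\begin{proof}
By \eqref{simon}, $f(\Sigma)$ is covered by $C(\Lambda,\rho)$ balls of radius $\rho/2$ whose doubles have universally bounded overlap. Summing the local inequalities proves all claims up to \eqref{sobglob}. In particular, $\|v\|_2\le C\|Dv\|_1$ if $|\{v\neq0\}|\le a_0$ with $a_0$ small.

Let $t_j$ be the least $t\ge0$ with $|\{|v|>t\}|\le2^{-j}a$, and let $A_j=\{t_j<|v|<t_{j+1}\}$. Then $t_0\le a^{-1/2}\|v\|_2$ and $t_j\uparrow\|v\|_\infty$. The last inequality, applied to $\min\{(|v|-t_j)_+,t_{j+1}-t_j\}$, gives
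$$t_{j+1}-t_j\le C(2^{-j}a)^{-1/2}\int_{A_j}|Dv|\le C\|Dv\|_{L_2(A_j)}\le C(2^{-j}a)^{1/4}\|Dv\|_4 .$$
The $A_j$ are disjoint. We sum the $L_2$-bound over $j<n$ and the $L_4$-bound over $j\ge n$ to obtain \eqref{BG}.
\end{proof}

\subsection{Reformulation of the problem}

For $\xi\in C_c^\infty(\R^3;\R^3)$, consider the variation $(\Sigma,f+s\,\xi\circ f,c)$. At $s=0$, the derivatives of $dA$, $\nu$ and $D\varphi$, for a fixed function $\varphi$ on $\Sigma$, are
$$\diver_\Gamma\xi\,dA,\qquad-\nu_iD\xi_i,\qquad -D_i\varphi\,D\xi_i+(D\xi_i\cdot D\varphi)\nu_i\nu .$$
Hence the first variation of $\cE$ has the form
\begin{equation}\label{sigma}
\cE'[\xi]=\int\sigma(u,Du,\nabla\xi,\nabla^2\xi),\qquad|\sigma|\le C\big(e|\nabla\xi|+e^{1/2}|\nabla^2\xi|\big),
\end{equation}
where $\sigma$ is continuous and is linear in $(\nabla\xi,\nabla^2\xi)$. This expression makes sense on branched membranes. Similarly,
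\begin{equation}\label{sigmaR}
|\cR'[\xi]|\le C(\xi)\int_{f^{-1}(\operatorname{supp}\nabla\xi)}\big(1+|Du|^4+|D^2u|^2\big).
\end{equation}
The variation has normal velocity $\xi\cdot\nu$, and the normal derivative of $c$ along it is $-\xi\cdot Dc$. On a smooth membrane, the definitions of $\mu$ and $V$ and \eqref{id1} therefore give
\begin{equation}\label{forceeps}
\begin{aligned}
\cE'[\xi]+\eps\cR'[\xi]&=-\int(V+cH\mu)\,\xi\cdot\nu-\int\mu\,\xi\cdot Dc\\
&=\int(cD\mu-V\nu)\cdot\xi+c\mu\diver_\Gamma\xi .
\end{aligned}
\end{equation}

\begin{defi}
A branched membrane is \emph{balanced} if it has the following properties.
\begin{itemize}
\item[(a)] Outside a finite subset of $\Sigma$, $Du$ and $D^2u$ are of class $W^1_{2,\rm loc}$.
\item[(b)] The functions $\mu$ and $V$, defined almost everywhere by \eqref{mu} and \eqref{V}, satisfy $\mu\in W^1_2(\Sigma)$ and $\int V^2<\infty$.
\item[(c)] For all $\xi\in C_c^\infty(\R^3;\R^3)$,
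\begin{equation}\label{force}
\cE'[\xi]=\int(cD\mu-V\nu)\cdot\xi+c\mu\diver_\Gamma\xi .
\end{equation}
\end{itemize}
\end{defi}

The fields $\xi$ need not vanish at the exceptional points. So (c) says that no external force or torque acts there.

\begin{defi}\label{def:sol}
A family $M(t)$, $t\ge0$, of branched membranes is a \emph{generalized solution} of \eqref{CH}--\eqref{V} if the following holds.
\begin{itemize}
\item[(a)] $\cF(M(t))$ is locally bounded and $t\mapsto\omega(M(t))$ is continuous.
\item[(b)] $M(t)$ is balanced for almost every $t$, and $\cD\in L_{1,\rm loc}([0,\infty))$.
\item[(c)] There is $h\in L_{2,\rm loc}([0,\infty))$ such that, for all $t_1<t_2$, $\varphi\in C_c^\infty(\R^3)$ and $\xi\in C_c^\infty(\R^3;\R^3)$,
\begin{gather}
\Big[\int c\varphi\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int\big(cV\nu-m(c)D\mu\big)\cdot\nabla\varphi\,dt,\label{w1}\\
\Big[\int\xi\cdot\nu\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int V\diver_{\R^3}\xi\,dt,\label{w2}\\
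\Big|\Big[\int\varphi\Big]_{t_1}^{t_2}-\int_{t_1}^{t_2}\!\!\int V\nu\cdot\nabla\varphi\,dt\Big|\le\sup|\varphi|\int_{t_1}^{t_2}h\,dt.\label{w3}
\end{gather}
\end{itemize}
\end{defi}

Equation \eqref{w1} is the weak form of \eqref{CH}. Equation \eqref{w2} says that $V$ is the normal velocity in the distributional sense, as in \cite{LS95}. Inequality \eqref{w3} says the same in the sense of the $L_2$-flows of \cite{MR08}, which also sees coinciding sheets of opposite orientation. By \eqref{id1} and \eqref{id2}, classical solutions of the $\eps$-system satisfy \eqref{w1}--\eqref{w3} with $h=\int|HV|$.

\section{A priori estimates}\label{sec:est}

We first show that a subcritical bound gives full regularity.

\begin{proposition}\label{pro:sub}
Fix $\eps\in[0,1]$. Let a classical solution of the $\eps$-system on $[0,T)$, $T<\infty$, satisfy \eqref{Lambda} and $\sup_t\|Du\|_4\le\Lambda$. Then
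$$\|c\|_\infty+\|D^ku\|_\infty\le C(k,\eps,\Lambda,\tau)\quad\text{on }[\tau,T)$$
for all $k\ge1$ and $\tau>0$, and the solution extends beyond $T$. In particular, for $\eps>0$ every maximal classical solution is global.
\end{proposition}

\begin{proof}
By \eqref{simon} and H\"older's inequality, $\int_{B_\rho(x)}|Du|^2\le C\rho$. So \eqref{small} holds with $\delta$ as small as we please, and $c$ is bounded by \eqref{BG}. All coefficients are therefore bounded.

Let $s=2$ if $\eps=0$ and $s=3$ otherwise. Then $V=Q_{2s-1}$ and $\cB=P_{2s}+Q_{2s-1}$. From \eqref{id1}, \eqref{id2} and \eqref{ueps} we get, for $k\ge2$,
$$\partial^\bullet D^ku=-d(-\Delta)^sD^ku+P_{k+2s}+Q_{k+2s-1},$$
where $d=d_2$ or $d=\eps d_3$. We multiply by $D^ku$ and integrate by parts until no factor has order above $k+s$. The leading term gives $-\int d\,D^{k+s}u\cdot D^{k+s}u$. Every other term is critical of order $2(k+s)$ or has lower order. Choosing $\delta$ small in dependence on $k$, Lemma \ref{lem:glob} yields
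$$Y_k'+C^{-1}Y_{k+s}\le C,\qquad Y_k\le CY_{k+s}^{(k-1)/(k+s-1)} .$$
The damping is superlinear, so $Y_k\le C$ on $[\tau,T)$ regardless of $Y_k(0)$. The pointwise bounds follow from \eqref{BG}.

Now $V$, $\partial^\bullet c$ and all their derivatives are bounded. As in \cite{KS02}, the metrics stay uniformly equivalent and $(f,c)$ converges smoothly as $t\uparrow T$, so the solution extends. If $\eps>0$, the bound for $\|Du\|_4$ is a consequence of \eqref{Lambda}.
\end{proof}

For $\eps=0$, a singularity can only arise through concentration of energy, although the energy does not bound $c$.

\begin{proposition}\label{pro:crit}
There is $\delta>0$, depending only on the constitutive functions, with the following property. Let a classical solution of \eqref{CH}--\eqref{V} on $[0,T)$, $T<\infty$, satisfy \eqref{Lambda}, and let \eqref{small} hold at all times. Then
$$\|c\|_\infty+\|D^ku\|_\infty\le C(k,\Lambda,\rho,\tau)\quad\text{on }[\tau,T)$$
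for all $k\ge1$ and $\tau>0$, and the solution extends beyond $T$.
\end{proposition}

\begin{proof}
Put $y=Y_2$ and $\ell=\log y$. We work at a time with $y\ge y_0$, where $y_0=y_0(\Lambda,\rho)$ is large. The symbol $\lesssim$ hides constants that depend on $\Lambda$ and $\rho$, but not on $y_0$. Lemma \ref{lem:glob} and one integration by parts give
\begin{equation}\label{chain}
\|Du\|_4^4\lesssim y\lesssim Y_3^{1/2},\qquad y\lesssim Y_4^{1/3},\qquad Y_3\lesssim(yY_4)^{1/2}\lesssim Y_4^{2/3}.
\end{equation}
Inequality \eqref{BG} with $a=a_0$ and $n=\lceil\log_2y\rceil$ shows that $\|c\|_\infty^2\lesssim\ell$. The coefficients in the terms $Q_j$ are thus bounded by a power $\ell^q$, and any positive power of $y$ dominates $\ell^q$. From \eqref{mueps}, \eqref{Veps} and Lemma \ref{lem:glob} we obtain
\begin{equation}\label{crude}
\|\mu\|_2^2\lesssim y,\qquad\|D\mu\|_4^2\lesssim Y_4^{5/6},\qquad\cD\lesssim\ell\,Y_3 .
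\end{equation}

\emph{Step 1: the energy estimate.} We insert \eqref{Veps} and \eqref{ueps} into \eqref{dy} and use \eqref{bochner}. The critical terms are absorbed by Lemma \ref{lem:glob}. This fixes $\delta$, independently of $\Lambda$ and $\rho$. The terms containing $Q_2$ or $Q_3$ have order at most $7$. For some $\kappa>0$ we find
$$y'+3\kappa Y_4\lesssim\ell^qY_4^{5/6}+Y_4^{1/2}\|\cB\|_2+\|c\|_\infty\|\mu\|_\infty\int|HP_5| .$$
A monomial in $HP_5$ either is bounded by $C|Du|^2|D^4u|$ or has only factors of order at most $3$. So $\int|HP_5|\lesssim(yY_4)^{1/2}$ by \eqref{chain}. Furthermore,
\begin{align*}
\|\cB\|_2&\le\|c\|_\infty\|H\|_\infty(\|D\mu\|_2+\|V\|_2)+\|\mu\|_\infty\|D(cH)\|_2\\
&\lesssim\ell^{1/2}\big(\|H\|_\infty\cD^{1/2}+\|\mu\|_\infty y^{1/2}\big).
\end{align*}
For large $y_0$, Young's inequality now gives
\begin{equation}\label{step1}
y'+2\kappa Y_4\lesssim\ell\big(\cD\|H\|_\infty^2+y\|\mu\|_\infty^2\big).
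\end{equation}

\emph{Step 2: the supremum norms.} We cannot afford to lose a second factor $\ell$. We therefore use \eqref{BG} with $a=\ell^3/y$ and $n=\lceil9\log_2\ell\rceil$, which gives
$$\|v\|_\infty^2\lesssim\log\ell\,\|Dv\|_2^2+\ell^{-3}\big(y\|v\|_2^2+y^{-1/2}\|Dv\|_4^2\big).$$
By \eqref{sobglob} applied to $|DH|^2$, we have $\|DH\|_4^2\lesssim(yY_3)^{1/2}$. Using also \eqref{crude}, we get
$$\|H\|_\infty^2\lesssim y\log\ell+\ell^{-3}Y_3^{1/2},\qquad \|\mu\|_\infty^2\lesssim\cD\log\ell+\ell^{-3}\big(y^2+y^{-1/2}Y_4^{5/6}\big).$$
By \eqref{crude} and \eqref{chain}, the right side of \eqref{step1} is then at most a constant times
$$\cD\,y\,\ell\log\ell+\ell^{-1}Y_3^{3/2}+\ell^{-2}\big(y^3+y^{1/2}Y_4^{5/6}\big)\lesssim\cD\,y\,\ell\log\ell+\ell^{-1}Y_4 .$$
The last term is absorbed if $y_0$ is large. Since $y^3\lesssim Y_4$, we arrive at
\begin{equation}\label{osgood}
y'+C^{-1}y^3\le C\,\cD\,y\log y\,\log\log y\qquad\text{whenever }y\ge y_0 .
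\end{equation}

\emph{Step 3: integration.} Let $\Phi=\log\log\log\max\{y,y_0\}\ge0$. By \eqref{osgood}, $\Phi'+\Phi^2\le C(\cD+1)$ almost everywhere. For $t_1\in[0,T)$, the function $\psi(t)=\Phi(t)-C\int_{t_1}^t(\cD+1)$ satisfies $\psi'\le-(\psi_+)^2$. Hence $\psi(t)\le1/(t-t_1)$. With $t-t_1=\tau/2$ and \eqref{Lambda}, this bounds $y$, and so $\|Du\|_4$, on $[\tau/2,T)$. Proposition \ref{pro:sub} completes the proof.
\end{proof}

The last estimate concerns a single time and is uniform in $\eps$. We decrease $\delta$ so that it holds as well, and keep $\delta$ fixed afterwards.

\begin{proposition}\label{pro:ell}
Let $\eps\in[0,1]$, and let $M$ be a smooth membrane with $\cF+\cD\le\Lambda$ and $\int_{B_{2r}(x)}|Du|^2\le\delta$. Then, with norms over $B_{r/2}(x)$ and for every $p<\infty$,
$$\|D^3u\|_2+\eps^{1/2}\|D^4u\|_2+\|\mu\|_2+\|c\|_p+\|Du\|_p+\|D^2u\|_p\le C(\Lambda,r,p).$$
\end{proposition}

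\begin{proof}
By \eqref{sob} and a cut-off, $c$ is bounded in $L_p(B_r(x))$ for all $p<\infty$. Let $\zeta=(1-|f-x|/r)_+$ and
$$A^2=1+\eps+\int\zeta^{48}\big(|D^3u|^2+\eps|D^4u|^2\big).$$
We apply Lemma \ref{lem:int} with $k=3$, $\eta=\zeta^{12}$ to terms without $\eps$, and with $k=4$, $\eta=\zeta^8$ to terms with a factor $\eps$. In the second case we use that $\eps Y^\vartheta\le(\eps Y)^\vartheta\le A^{2\vartheta}$ for $0\le\vartheta\le1$.

Multiply \eqref{Veps} by $\zeta^{48}\Delta H$ and the gradient of \eqref{mueps} by $-\zeta^{48}D\Delta c$. Add the results, integrate, and integrate by parts once in the two linear $\eps$-terms. The leading part is
$$\int\zeta^{48}\big(\alpha(\Delta H)^2+\gamma|D\Delta c|^2+\eps|D\Delta H|^2+\eps(\Delta^2c)^2\big),$$
to which we apply \eqref{bochner}. The critical terms are absorbed if $\delta$ is small, depending only on the constitutive functions. The terms containing $D\zeta$ have weight $\zeta^{47}$, and have order $5$, or order $7$ and a factor $\eps$. They are bounded by $CA^{5/3}$. Finally,
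$$\|\zeta^{24}Q_2\|_2\le C\|\zeta^{18}(1+|Du|^2+|D^2u|)\|_4\le CA^{3/4}.$$
Since $\|V\|_2+\|D\mu\|_2\le C$, we conclude that
\begin{equation}\label{A}
A^2\le CA^{7/4}+CA\,\|\zeta^{24}cH\mu\|_2 .
\end{equation}

To estimate the last norm, let $I=\|\zeta^{17}\mu\|_2$. Testing \eqref{mueps} with $\zeta^{34}\mu$ gives
\begin{align*}
I^2&\le I\,\|\zeta^{17}(-\gamma\Delta c+P_2+Q_1)\|_2+C(I+\|D\mu\|_2)\,\eps\|\zeta^{16}J\|_2\\
&\le CIA^{1/2}+C(I+1)A^{2/3}.
\end{align*}
Thus $I\le CA^{2/3}$, and \eqref{sob} yields $\|\zeta^{18}\mu\|_8\le C(I+\|D\mu\|_2)\le CA^{2/3}$. Consequently
$$\|\zeta^{24}cH\mu\|_2\le\|c\|_{L_8(B_r(x))}\|\zeta^6H\|_4\|\zeta^{18}\mu\|_8\le CA^{1/4+2/3}=CA^{11/12}.$$
Now \eqref{A} shows that $A\le C$. The remaining bounds follow from Lemma \ref{lem:int}(a).
\end{proof}

\section{Global existence}\label{sec:global}

We begin by restarting the flow from an unbranched membrane.

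\begin{proposition}\label{pro:restart}
Let $M_0$ be an unbranched membrane. Then there is a classical solution of \eqref{CH}--\eqref{V} on an interval $(0,t_0]$ which has the same mass as $M_0$ and satisfies
$$\lim_{t\downarrow0}\omega(M(t))=\omega(M_0),\qquad\cE(M(t))+\int_0^t\cD\,ds\le\cE(M_0).$$
The same inequality holds for $\cE_*$.
\end{proposition}

\begin{proof}
We mollify $f_0$ and $c_0$ in charts. Since $df_0\in W^1_2$, Poincar\'e's inequality shows that the mollified differentials are uniformly close to the essential range of $df_0$, which is a compact set of injective matrices (cf.\ \cite[\S2]{KL12}). We obtain smooth membranes $M_k$ with uniformly equivalent metrics, $f_k\to f_0$ in $W^2_2$ and $c_k\to c_0$ in $W^1_2$. By (R), their masses and energies converge to those of $M_0$. Let $M_k(t)$ be the corresponding maximal classical solutions.

Choose $\rho>0$ such that $\sup_x\int_{B_{3\rho}(x)}e<\lambda\delta$ on $M_0$. We claim that, for some $t_0>0$ and all large $k$, $M_k(t)$ satisfies \eqref{small} as long as it exists and $t\le t_0$. Otherwise \eqref{small} fails at times $s_k\to0$, along a subsequence. By Lemma \ref{lem:time} and Proposition \ref{pro:compact} we may assume $M_k(s_k)\to M'$ with $\omega(M')=\omega(M_0)$. By Lemma \ref{lem:local}, $M'$ and $M_0$ have the same measure $f_\#(e\,dA)$. By \eqref{decayeps}, $\limsup\cF(M_k(s_k))\le\cF(M_0)$. This contradicts Proposition \ref{pro:compact}(c) and the choice of $\rho$.

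By Proposition \ref{pro:crit}, the solutions exist on $[0,t_0]$, with uniform bounds for $c$ and all $D^ju$ on each interval $[\tau,t_0]$. For small $t_0$ they stay in a fixed ball, by Lemma \ref{lem:time}. By the compactness theorem for immersions with bounded area and bounded derivatives of $L$ \cite{La85,Br15}, a subsequence of $M_k(t_0)$ converges smoothly after reparametrization. Integrating the equations in time, we get smooth subconvergence on compact subsets of $(0,t_0]$ to a classical solution. Its properties follow from Lemma \ref{lem:time}, \eqref{decay} and Fatou's lemma.
\end{proof}

In the presence of branch points we use the $\eps$-system. We first pass to the limit at a fixed time.

\begin{proposition}\label{pro:fixed}
Let $M_k\to M$ and $0\le\eps_k\to0$. Let $\mu_k,V_k,\cD_k$ be the quantities of the $\eps_k$-system on $M_k$, and assume $\sup_k\cD_k<\infty$. Then $M$ is balanced, $\cD(M)\le\liminf\cD_k$, and
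\begin{equation}\label{conv}
\int\varphi(f_k,u_k)\cdot(V_k,D\mu_k)\to\int\varphi(f,u)\cdot(V,D\mu)
\end{equation}
for every continuous $\varphi:\R^7\to\R^4$ with $|\varphi|\le C(1+|c|)$.
\end{proposition}

\begin{proof}
We may pass to subsequences. So assume that the measures $(f_k)_\#(|Du_k|^2dA)$ converge vaguely, and let $S\subset\R^3$ be the finite set of atoms of the limit of mass at least $\delta$. By \eqref{LY} we may add $f^{-1}(S)$ to $Z$. The bounds of Proposition \ref{pro:ell} hold over each compact subset of $\R^3\setminus S$ for large $k$.

On compact subsets of $\Sigma\setminus Z$, the functions $u_k$, $Du_k$, $D^2u_k$ and $\mu_k$ are thus bounded in $W^1_2$. Hence $D^iu_k\to D^iu$ in every $L_p$, $p<\infty$, for $i\le2$, and $D^3u_k\rightharpoonup D^3u$ in $L_2$. The terms $\eps_k\diver_\Gamma J_k$, $\eps_kP_5$ and $\eps_kD\Delta H_k$ are $O(\eps_k^{1/2})$ in $L_1$. We can therefore pass to the limit in \eqref{mueps} and \eqref{Veps} against test functions. It follows that $\mu_k\rightharpoonup\mu$ in $W^1_{2,\rm loc}$ and $V_k\rightharpoonup V$ in $L_{2,\rm loc}$, with $\mu$ and $V$ given by \eqref{mu} and \eqref{V}. Lower semicontinuity gives the bound for $\cD(M)$. Then $\mu\in W^1_2(\Sigma)$, because punctures are removable.

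By (P) and \eqref{coercive}, the functions $c_k^2$ are equi-integrable. Hence so are $(1+|c_k|)(|V_k|+|D\mu_k|)$, and Proposition \ref{pro:compact}(a) gives \eqref{conv}.

Suppose that $\xi$ is constant near each point of $S$. Then Proposition \ref{pro:ell} applies on $\operatorname{supp}\nabla\xi$. It shows that the integrands $\sigma$ in \eqref{sigma} and $c_k\mu_k\diver_\Gamma\xi$ are equi-integrable, and that $\eps_k\cR'[\xi]\to0$ by \eqref{sigmaR}. So \eqref{forceeps} turns into \eqref{force}.

For general $\xi$, take cut-off functions with $\chi_j(s)=1$ for $s\le\exp(-2j)$, $\chi_j(s)=0$ for $s\ge\exp(-j)$, and $s|\chi_j'|+s^2|\chi_j''|\le C/j$. Set
$$\xi_j(x)=\xi(x)-\sum_{a\in S}\chi_j(|x-a|)\big(\xi(x)-\xi(a)\big).$$
Then $\xi_j\to\xi$ uniformly, and $\nabla\xi_j\to\nabla\xi$ boundedly on $\R^3\setminus S$. Summing the area bound in \eqref{simon} over dyadic shells gives $\int|\nabla^2(\xi_j-\xi)|^2\le C/j$. Since $c\mu$ is integrable, \eqref{sigma} allows us to pass from $\xi_j$ to $\xi$ in \eqref{force}.
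\end{proof}

In the next proof the subsequences depend on time, and we identify their limits through $\omega$. A similar device is used for the Stefan problem in \cite{Ro04}.

\begin{proposition}\label{pro:weak}
Let $M_k\to M_0$. Then there is a generalized solution with $M(0)=M_0$ which conserves mass and satisfies
$$\cE(M(t))+\int_0^t\cD\,ds\le\limsup_k\cE(M_k)\quad\text{for all }t\ge0 .$$
The same inequality holds for $\cE_*$.
\end{proposition}

\begin{proof}
Disjoint unions of generalized solutions are generalized solutions. After passing to a subsequence along which each component and its energies converge, we may thus assume that $\Sigma_k$ is connected. Choose $0<\eps_k\to0$ with $\eps_k\cR(M_k)\to0$. Let $M_k(t)$ be the solution of the $\eps_k$-system starting at $M_k$. It is global by Proposition \ref{pro:sub}, and \eqref{Lambda} holds uniformly in $k$ on bounded intervals.

By Lemma \ref{lem:time} we may assume that the areas converge locally uniformly in $t$. Let $T_e\in[0,\infty]$ be the first zero of their limit. For $t\ge T_e$ we let $M(t)$ be empty. On compact subintervals of $[0,T_e)$ the surfaces stay in a fixed ball, by Lemma \ref{lem:time} and \eqref{simon}. The same lemma and the Arzel\`a--Ascoli theorem give a subsequence such that $\omega(M_k(t))\to\omega_t$ for all $t<T_e$, where $\omega_t$ is continuous in $t$. We may also assume that $\int|H_kV_k|$ converges weakly in $L_{2,\rm loc}([0,\infty))$ to a function $h$.

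Let $\underline\cD(t)=\liminf_k\cD_k(t)$. This function is locally integrable by Fatou's lemma. For each $t\in(0,T_e)$, choose a subsequence which realizes $\underline\cD(t)$ and along which $M_k(t)$ converges. Call the limit $M(t)$, and put $M(0)=M_0$. Then $\omega(M(t))=\omega_t$, and mass is conserved. If $\underline\cD(t)<\infty$, Proposition \ref{pro:fixed} shows that $M(t)$ is balanced and $\cD(t)\le\underline\cD(t)$.

Let $g_k(t)$ and $g(t)$ be the two integrals in \eqref{conv}, taken on $M_k(t)$ and $M(t)$. Consider any subsequence along which $\cD_k(t)$ is bounded. Each of its limits is balanced and has the measure $\omega_t$. Since $V$ and $D\mu$ are functions of $u,\dots,D^3u$, Lemma \ref{lem:local} and \eqref{conv} show that $g_k(t)\to g(t)$ along this subsequence.

In particular, $g(t)$ is the limit of $g_k(t)$ over the indices with $\cD_k(t)\le\underline\cD(t)+1$, so $g$ is measurable. The function $\cD$ is measurable as well. Indeed, $V$ and $D\mu$ are Borel functions of $(f,u)$, so $\cD(t)$ is the supremum of
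$$\int2V\varphi_0-\varphi_0^2+m(c)\big(2D\mu\cdot\varphi_1-|\varphi_1|^2\big)$$
over a fixed countable family of test functions $(\varphi_0,\varphi_1)$ of $(f,u)$.

Let $T<T_e$. For each $R$, the function $(g_k-g)1_{\{\cD_k\le R\}}$ tends to zero in $L_1(0,T)$ by dominated convergence. The set $\{\cD_k>R\}$ has measure at most $\Lambda/R$, and $g_k-g$ is bounded in $L_2(0,T)$. Hence $g_k\to g$ in $L_1(0,T)$. We can now pass to the limit in \eqref{w1}--\eqref{w3} for $t_2<T_e$. The energy inequalities for $t<T_e$ follow from \eqref{decayeps}, Proposition \ref{pro:compact}(b) and Fatou's lemma.

If $T_e<\infty$, the area and $\int|c|$ tend to zero as $t\uparrow T_e$, and $\cE,\cE_*\ge-C|\Sigma|$. So all assertions extend to $t\ge T_e$.
\end{proof}

We can now state and prove the main result.

\begin{theorem}\label{thm:main}
Assume (R) and (P), and let $M_0$ be any smooth membrane. Then \eqref{CH}--\eqref{V} has a generalized solution $M(t)$, $0\le t<\infty$, with $M(0)=M_0$ and the following properties.
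\begin{itemize}
\item[(a)] The mass $\int c$ is constant, and for all $t\ge0$
$$\cE(M(t))+\int_0^t\!\int\big(V^2+m(c)|\nabla_\Gamma\mu|^2\big)\,ds\le\cE(M_0).$$
Here $\alpha^G$ is normalized as in Section \ref{sec:reg}. The same inequality holds for $\cE_*$.
\item[(b)] There are $T_b\in(0,\infty]$ and a set $\cT\subset(0,T_b)$, with finitely many points in each bounded interval, such that the solution is classical on each component of $[0,T_b)\setminus\cT$. On the first component it is the maximal classical solution starting at $M_0$. At each time in $\cT$ the membrane is unbranched and $\cE$ drops by at least $\lambda\delta$, a constant depending only on the constitutive functions.
\item[(c)] If $T_b<\infty$, then $M(T_b)$ has a branch point and satisfies $\frac14\int H^2\ge12\pi$.
\item[(d)] Suppose that the integrand of $\cE_*$ is always at least $\frac\theta4H^2$ for some $\theta>0$. If $\cE_*(M_0)<12\pi\theta$, then $T_b=\infty$.
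\end{itemize}
\end{theorem}

\begin{proof}
We start with the maximal classical solution. Suppose that it ends at a time $T<\infty$. By Lemma \ref{lem:time}, each component either stays in a bounded set or has area tending to zero, and $\omega(M(t))$ converges as $t\uparrow T$. By Proposition \ref{pro:crit}, there are $t_k\uparrow T$ and $x_k\in\R^3$ with
$$\int_{B_{1/k}(x_k)}|Du(t_k)|^2>\delta .$$
A subsequence of $M(t_k)$ converges to a branched membrane, which we take as $M(T)$. It has the same mass as $M_0$, and the inequalities in (a) hold at $T$ by Proposition \ref{pro:compact}(b). Letting $\rho\to0$ in Proposition \ref{pro:compact}(c), we find
\begin{equation}\label{drop}
\cF(M(T))\le\lim_{t\uparrow T}\cF(M(t))-\lambda\delta .
\end{equation}
The area is continuous, so the same holds for $\cE$.

If $M(T)$ has a branch point, we set $T_b=T$ and continue for all later times by Proposition \ref{pro:weak}, applied to the sequence $M(t_k)$. Otherwise we put $T$ into $\cT$, restart by Proposition \ref{pro:restart}, extend to a maximal classical solution, and repeat the argument. If no branch point ever occurs, we set $T_b=\infty$.

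By \eqref{decayeps} and \eqref{drop}, the nonnegative function $\exp(-C_0t)\cF(M(t))$ does not increase during this process, and it drops by at least $\exp(-C_0T)\lambda\delta$ at each $T\in\cT$. So only finitely many restarts occur in a bounded interval, and the solution is defined for all $t\ge0$. The measure $\omega$ is continuous at the junctions and $\int c^2$ is locally bounded. Hence \eqref{w1}--\eqref{w3} hold across the junctions. The energy inequalities of the pieces add up to (a).

This proves (a) and (b). Assertion (c) is Lemma \ref{lem:parity}. Under the hypotheses of (d), (a) gives $\frac14\int H^2<12\pi$ at all times, so $T_b=\infty$ by (c).
\end{proof}

\begin{remark}
Let $\alpha^G$ be constant, $\bar H=0$ and $\Psi\ge0$. Then the condition in (d) reads
$$\int_{\Gamma_0}\Big(\frac12\alpha(c_0)H^2+\frac\gamma2|\nabla_\Gamma c_0|^2+\Psi(c_0)\Big)<24\pi\inf\alpha .$$
The right side is the bending energy of three round spheres of rigidity $\inf\alpha$. The threshold thus lies above the least bending energy needed for two vesicles.
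\end{remark}

\begin{corollary}
The Willmore flow $V=-\frac12(\Delta_\Gamma H+|L^\circ|^2H)$, and the Helfrich flow with any constant spontaneous curvature and surface tension, have a global generalized solution for every smooth closed oriented surface immersed in $\R^3$. For the Willmore flow with $\frac14\int H^2<12\pi$ initially, this solution is classical except at finitely many times.
\end{corollary}

\begin{proof}
Take $m$ and $\bar H$ constant, $\alpha=-\alpha^G=\frac12$, $\Psi(s)=\Psi_0+s^4$ and $c_0=0$. By uniqueness, $c\equiv0$ is preserved by all the $\eps$-systems, and hence by the whole construction. For $\bar H=\Psi_0=0$ we have $\cE_*=\frac14\int H^2$, so (d) applies with $\theta=1$. Moreover $\cE=\frac14\int|L|^2\ge0$, so $\cT$ has at most $\cE(M_0)/(\lambda\delta)$ points.
\end{proof}

If the energy controls the area, the solution also approaches equilibria.

\begin{corollary}
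Suppose that \eqref{coercive} holds with $K=0$, for instance because $\bar H=0$ and $\inf\Psi>0$. Then $\cT$ is finite. Moreover, there are times $t_j\to\infty$, finitely many balanced membranes $M^i$ with $V=0$ and $\nabla_\Gamma\mu=0$, and translations $x^i_j\in\R^3$ such that
$$\omega(M(t_j))-\sum_i\omega(M^i+x^i_j)\to0$$
in the bounded Lipschitz norm.
\end{corollary}

\begin{proof}
Now $\cE=\cF\ge0$, so $\cT$ is finite and \eqref{Lambda} holds on $[0,\infty)$. If $T_b=\infty$, choose $t_j\to\infty$ with $\cD(t_j)\to0$, and let $M_j=M(t_j)$. If $T_b<\infty$, consider the union of those approximating components in the proof of Proposition \ref{pro:weak} for which $T_e=\infty$. For this union, $\underline\cD$ is integrable up to $t=\infty$. So we can choose $t_j\to\infty$ and then approximating membranes $M_j$ at time $t_j$ for which $\eps$, $\cD$ and the distance from $\omega(M_j)$ to $\omega(M(t_j))$ are less than $1/j$. In both cases we translate each component of $M_j$ to the origin and apply Propositions \ref{pro:compact} and \ref{pro:fixed}.
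\end{proof}

We end with two comments on the scope of these results.

\begin{remark}
Proposition \ref{pro:weak} starts the flow from every branched surface that is a limit of smooth immersions with bounded energy. For this class of surfaces, and in the sense of Definition \ref{def:sol}, it answers \cite[Open Question II.17]{LMR}. The energy at later times is bounded by the limiting energy of the approximating immersions, which exceeds that of the branched surface by the energy of the collapsed bubbles.
\end{remark}

\begin{remark}
We do not claim uniqueness after the first singular time. After $T_b$ we obtain regularity in space for almost every time, but not smoothness in space and time. In that regime we also do not identify the remainder in \eqref{w3} with its classical value $-\iint\varphi HV$, because the products $H_kV_k$ may concentrate.
\end{remark}

\begin{thebibliography}{99}

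\bibitem{BGN17} J.W. Barrett, H. Garcke, R. N\"urnberg, Finite element approximation for the dynamics of fluidic two-phase biomembranes, ESAIM Math. Model. Numer. Anal. 51 (2017).

\bibitem{BHW03} T. Baumgart, S.T. Hess, W.W. Webb, Imaging coexisting fluid domains in biomembrane models coupling curvature and line tension, Nature 425 (2003).

\bibitem{Bl09} S. Blatt, A singular example for the Willmore flow, Analysis 29 (2009).

\bibitem{BS26} S. Blatt, M. Schlierf, A new localization approach for Willmore flows: asymptotic analysis for the Dirichlet problem, arXiv:2610.26602.

\bibitem{BKS} K. Brazda, M. Kru\v z\'ik, U. Stefanelli, Generalized minimizing movements for the varifold Canham--Helfrich flow, arXiv:2207.03426.

\bibitem{Br15} P. Breuning, Immersions with bounded second fundamental form, J. Geom. Anal. 25 (2015).

\bibitem{BG80} H. Brezis, T. Gallouet, Nonlinear Schr\"odinger evolution equations, Nonlinear Anal. 4 (1980).

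\bibitem{CL14} J. Chen, Y. Li, Bubble tree of branched conformal mappings and applications to the Willmore functional, Amer. J. Math. 136 (2014); arXiv:1112.1818.

\bibitem{DMRS} A. Dall'Acqua, M. M\"uller, F. Rupp, M. Schlierf, Dimension reduction for Willmore flows of tori: fixed conformal class and analysis of singularities, arXiv:2502.12606.

\bibitem{DMSS} A. Dall'Acqua, M. M\"uller, R. Sch\"atzle, A. Spener, The Willmore flow of tori of revolution, Anal. PDE 17 (2024).

\bibitem{ES10} C.M. Elliott, B. Stinner, A surface phase field model for two-phase biological membranes, SIAM J. Appl. Math. 70 (2010).

\bibitem{ES10b} C.M. Elliott, B. Stinner, Modeling and computation of two phase geometric biomembranes using surface finite elements, J. Comput. Phys. 229 (2010).

\bibitem{GW} H. Garcke, M. Wilke, Analysis of a Cahn--Hilliard--Canham--Helfrich system for the evolution of a two-phase membrane, arXiv:2606.07272.

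\bibitem{KL12} E. Kuwert, Y. Li, $W^{2,2}$-conformal immersions of a closed Riemann surface into $\R^n$, Comm. Anal. Geom. 20 (2012); arXiv:1007.3967.

\bibitem{KS02} E. Kuwert, R. Sch\"atzle, Gradient flow for the Willmore functional, Comm. Anal. Geom. 10 (2002).

\bibitem{KS04} E. Kuwert, R. Sch\"atzle, Removability of point singularities of Willmore surfaces, Ann. of Math. 160 (2004).

\bibitem{LMR} T. Lan, D. Martino, T. Rivi\`ere, The analysis of Willmore surfaces and its generalizations in higher dimensions, arXiv:2511.01777.

\bibitem{La85} J. Langer, A compactness theorem for surfaces with $L_p$-bounded second fundamental form, Math. Ann. 270 (1985).

\bibitem{LS95} S. Luckhaus, T. Sturzenhecker, Implicit time discretization for the mean curvature flow equation, Calc. Var. Partial Differential Equations 3 (1995).

\bibitem{MBS} E. M\"ader-Baumdicker, J. Seidel, The Willmore energy landscape of spheres and avoidable singularities of the Willmore flow, arXiv:2506.23359.

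\bibitem{Ma02} C. Mantegazza, Smooth geometric evolutions of hypersurfaces, Geom. Funct. Anal. 12 (2002).

\bibitem{MS02} U.F. Mayer, G. Simonett, A numerical scheme for axisymmetric solutions of curvature-driven free boundary problems, with applications to the Willmore flow, Interfaces Free Bound. 4 (2002).

\bibitem{MS73} J.H. Michael, L. Simon, Sobolev and mean-value inequalities on generalized submanifolds of $\R^n$, Comm. Pure Appl. Math. 26 (1973).

\bibitem{MR08} L. Mugnai, M. R\"oger, The Allen--Cahn action functional in higher dimensions, Interfaces Free Bound. 10 (2008).

\bibitem{PR22} F. Palmurella, T. Rivi\`ere, The parametric approach to the Willmore flow, Adv. Math. 400 (2022).

\bibitem{Pi85} U. Pinkall, Regular homotopy classes of immersed surfaces, Topology 24 (1985).

\bibitem{PS16} J. Pr\"uss, G. Simonett, Moving Interfaces and Quasilinear Parabolic Evolution Equations, Birkh\"auser, 2016.

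\bibitem{Ro04} M. R\"oger, Solutions for the Stefan problem with Gibbs--Thomson law by a local minimisation, Interfaces Free Bound. 6 (2004).

\bibitem{Sc24} M. Schlierf, Introducing spontaneous curvature to the Helfrich flow: singularities and convergence, arXiv:2404.12820.

\bibitem{Si93} L. Simon, Existence of surfaces minimizing the Willmore functional, Comm. Anal. Geom. 1 (1993).

\bibitem{St85} M. Struwe, On the evolution of harmonic mappings of Riemannian surfaces, Comment. Math. Helv. 60 (1985).

\end{thebibliography}

\end{document}
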